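\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Combustion Fronts in Random Incompressible Flows in 2-D and 3-D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study reaction-advection-diffusion fronts with an ignition, Arrhenius or Zeldovich reaction in dimensions two and three. The flow is random, incompressible, of mean zero and of arbitrary amplitude. It is steady or time periodic and has finite range of dependence in space. We prove that a deterministic turbulent flame speed exists in every direction, with error $t^{1/2}\log t$, and that the equation homogenizes at an algebraic rate for arbitrary initial sets. The proof rests on a large scale Lipschitz estimate for the arrival time and on a stability estimate which needs no lower bound on $u_t$.
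\end{abstract}
\maketitle

\section{Introduction}

Consider a premixed flame stirred by a prescribed incompressible flow,
\begin{equation}\label{e.rda}
u_t+V(t,x)\cdot\nabla u=\Delta u+f(t,x,u)\quad\text{in }(0,\infty)\times\R^d,\qquad d\in\{2,3\}.
\end{equation}
Here $u\in[0,1]$ is the temperature and $f$ is a reaction of combustion type. The model cases are an ignition nonlinearity, which vanishes below a threshold, the Arrhenius nonlinearity $e^{-E/u}(1-u)$, and the Zeldovich nonlinearity $u^2(1-u)$. The coefficients are random with finite range of dependence in $x$, and are steady or periodic in $t$. The flow has mean zero and need not be small. The basic question is whether a flame started from $\{x\cdot e\le0\}$ has a deterministic \emph{turbulent flame speed} $\bar c(e)$, so that
\[
\tfrac1t\{u(t,\cdot)\ge\tfrac12\}\to\{x\cdot e\le\bar c(e)\}\quad\text{locally as }t\to\infty .
\]

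For more general initial data one passes to $u^\ep(t,x)=u(t/\ep,x/\ep)$, which solves
\begin{equation}\label{e.rdaep}
u^\ep_t+V(\tfrac t\ep,\tfrac x\ep)\cdot\nabla u^\ep=\ep\Delta u^\ep+\tfrac1\ep f(\tfrac t\ep,\tfrac x\ep,u^\ep).
\end{equation}
The expected limit is the indicator of a set moving with normal velocity $\bar c$. If this motion starts from a nonempty closed set $A$, its arrival time $\bar m(\cdot,A)$ is the unique nonnegative Lipschitz viscosity solution of
\begin{equation}\label{e.eikonal}
\bar c\big(\tfrac{\nabla\bar m}{|\nabla\bar m|}\big)|\nabla\bar m|=1\ \text{ in }\R^d\setminus A,\qquad \bar m=0\ \text{ on }A .
\end{equation}

For KPP reactions these questions reduce to the linearized equation and are well understood \cite{LS,NX,ZZ3}. A combustion front is not governed by its linearization, and no subadditive quantity is known which determines its planar speeds. The strongest results for such fronts in multidimensional random media are due to Zhang and Zlato\v s \cite{ZZ1,ZZ2}. They treat time independent ignition reactions with $V=0$, prove homogenization under finite range of dependence in $d\le3$, and obtain an algebraic rate for convex initial sets. To our knowledge the corresponding problem in a random flow has been open, even for steady flows. We solve it for steady and for time periodic flows.

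\begin{theorem}\label{t.main}
Let $d\in\{2,3\}$. Suppose that the random coefficients $(V,f)$ satisfy Assumption~\ref{as.main}, are stationary with finite range of dependence in $x$, and that $\E V\equiv0$. There is a deterministic Lipschitz function $\bar c:S^{d-1}\to(0,\infty)$ with the following property. Let $u$ solve \eqref{e.rda} with $u(0,\cdot)=\one_{\{x\cdot e\le0\}}$ and let $\mathcal T(x)=\inf\{s:u(s,x)\ge\frac12\}$. Then for $t\ge2$ and $\xi>0$,
\[
\P\Big(|\mathcal T(te)-\E\mathcal T(te)|>\xi\sqrt{t\log t}\Big)\le Ce^{-\xi^2/C},
\qquad
\Big|\E\mathcal T(te)-\frac t{\bar c(e)}\Big|\le C\sqrt t\,\log t .
\]
\end{theorem}

In the next statement $\theta$ is the upper bound for the ignition temperature from Assumption~\ref{as.main}. No convexity or regularity of the initial set is required.

\begin{theorem}\label{t.hom}
Under the same hypotheses, let $a\in(\theta,1)$, $\eta\in(0,\frac12)$, $q\ge1$, and let $R$ be sufficiently large depending on $a$. There is $C$ such that for each $t\ge2$ the following holds with probability at least $1-Ct^{-q}$. For every nonempty closed $A$, every solution of \eqref{e.rda} with
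\begin{equation}\label{e.data}
a\one_{A+B_R}\le u(0,\cdot)\le\one_{A+B_{2R}},
\end{equation}
and every $x$ with $|x|\le t$ and $\dist(x,A)\le t$,
\begin{align*}
u(s,x)&\ge1-\eta &&\text{if }\ s\ge\bar m(x,A)+Ct^{3/4}\log^{1/2}t,\\
u(s,x)&\le\eta &&\text{if }\ 0\le s\le\bar m(x,A)-Ct^{3/4}\log^{1/2}t .
\end{align*}
Moreover, almost surely, for every nonempty open set $O$, solutions of \eqref{e.rdaep} with $a\one_O\le u^\ep(0,\cdot)\le\one_O$ converge to $\one_{\{t>\bar m(x,\overline O)\}}$ locally uniformly off the set $\{t=\bar m(x,\overline O)\}$.
\end{theorem}

The strategy comes from Feldman's work on forced mean curvature flow in the plane \cite{F}. Armstrong and Cardaliaguet \cite{AC} had replaced subadditivity by concentration and approximate additivity of the arrival time from a half-space, using a pointwise Lipschitz bound on that arrival time. Feldman showed that a bound at large scales is enough, and derived one from a filling time estimate of Caffarelli and Monneau \cite{CM}. He handled the loss of local regularity by iterating a uniqueness estimate with exponentially bad constants, paying a bounded delay at each step.

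For \eqref{e.rda}, the counterpart of the pointwise Lipschitz bound is a positive lower bound for $u_t$ in the reaction zone. Such a bound underlies the stability argument of Fife and McLeod \cite{FM} and is used in \cite{ZZ1,ZZ2}. It cannot be expected in an unsteady flow, which may push the front backwards during part of each period. We prove a filling time estimate instead (Proposition~\ref{p.filling}). We then run Feldman's iteration on time intervals of geometrically growing length, which gives stability up to a logarithmic delay (Proposition~\ref{p.stability}).

A strong flow also destroys the explicit barriers available when $V=0$. We get around this with a rigidity property (Lemma~\ref{l.flux}): a bounded incompressible field of mean zero and finite range of dependence is almost surely the divergence of a \emph{bounded} matrix. Its heat kernel therefore satisfies deterministic Gaussian bounds at every scale.

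\subsection{Literature}
Surveys of fronts in heterogeneous media and flows were given by Xin \cite{X2,X3}. Combustion fronts in periodic flows were constructed by Xin \cite{X1} and by Berestycki and Hamel \cite{BH}. For random ignition reactions without a flow, Nolen and Ryzhik \cite{NR} proved the existence of the speed in $d=1$. Lin and Zlato\v s \cite{LZ} obtained Wulff shapes in $d\le3$, and homogenization for isotropic media. The papers \cite{ZZ1,ZZ2} were the first to bring the method of \cite{AC} to reaction-diffusion equations, and they also cover some infinite ranges of dependence, which we do not. For recent work on geometric motions see Fischer and Ingmanns \cite{FI}.

The results of \cite{LZ,ZZ1,ZZ2} rely on Zlato\v s's theorem \cite{Z} that ignition fronts have bounded width in $d\le3$. Our filling time estimate is a version of that theorem for time periodic flows, and two of its mechanisms are taken from \cite{Z}: propagation is slow where $f(u)/u$ is small, and a line of heat sources has infinite potential when $d\le3$. An extension of bounded width to divergence free drifts is announced in \cite{Z}, but we know of no published proof. The martingale argument goes back to Kesten \cite{K} and was adapted to PDE in \cite{ACS,AC}. Obtaining homogenization rates by doubling variables goes back to Capuzzo-Dolcetta and Ishii \cite{CI}.

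\subsection{Physical motivation and remaining questions}
Equation \eqref{e.rda} is the standard constant density, unit Lewis number model of a premixed flame. Chemical rates are negligible in the cold gas, so the relevant reactions are not of KPP type. Time periodic flows are the simplest planar flows with chaotic particle paths.

Three of our hypotheses are used in an essential way. The restriction $d\le3$ enters only in Proposition~\ref{p.filling}; bounded width can fail for $d\ge4$ even without a flow \cite{Z}. Time periodicity makes a point which has reacted once keep releasing heat. Mean zero is needed for the Gaussian bounds. We do not treat flows which decorrelate in time, or flows with nonzero mean.

\section{Setting and Preliminary Estimates}

\subsection{The random medium}
Fix constants $M\ge1$ and $0<\theta<\beta<1$, and positive functions $\alpha(\cdot)$ and $\kappa(\cdot)$ on $(0,\infty)$. Fix also an $M$-Lipschitz function $f_0$ on $[0,1]$ which is positive on $(\theta,1)$ and zero elsewhere.

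\begin{assumption}\label{as.main}
The pair $\omega=(V,f)$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $V$ and $f$ are $M$-Lipschitz in all variables and $1$-periodic in $t$. Also $|V|\le M$, $\nabla\cdot V=0$, and $f(t,x,0)=f(t,x,1)=0$.
\item $f(t,x,u)\ge f_0(u)$, and $f(t,x,\cdot)$ is nonincreasing on $[\beta,1]$.
\item For each $\zeta>0$, $f(t,x,v)-f(t,x,u)\le\zeta(v-u)$ when $0\le u\le v\le\alpha(\zeta)$.
\item For each $\delta>0$, if $f(t,x,u)>\delta$ and $u\le v\le\beta$ then $f(t,x,v)\ge\kappa(\delta)$.
\end{enumerate}
\end{assumption}

Any period can be made equal to $1$ by scaling. Condition (iv), which is of the type introduced in \cite{Z}, says that further heating does not switch the reaction off before $u$ is close to $1$. The assumption allows a variable ignition temperature. It covers $f=g(t,x)F(u)$ with $g$ Lipschitz, periodic in $t$ and between two positive constants, and $F$ any of the model nonlinearities, nonincreasing near $1$.

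Let $\Omega$ be the set of all such pairs. It is a compact metric space under local uniform convergence. For $U\subset\R^d$ let $\cF(U)$ be generated by the values $V(t,x)$ and $f(t,x,u)$ with $x\in U$. We write ``$\omega=\omega'$ on $U$'' if all these values agree. We are given a Borel probability measure $\P$ on $\Omega$ and a number $r_0>0$ such that:
\begin{enumerate}[label=$\circ$]
\item $\P$ is invariant under all translations in $x$;
\item $\cF(U)$ and $\cF(U')$ are independent when $\dist(U,U')\ge r_0$;
\item $\E V(t,x)=0$ for all $t,x$.
\end{enumerate}
For example, $V$ can be the curl of any time periodic, stationary, finite range potential which is uniformly bounded in $C^2$.

Since $\cF(U)$ is countably generated, the conditional law given $\cF(U)$ is almost surely carried by the media which agree with $\omega$ on $U$. So for bounded Borel $X$, almost surely,
\begin{equation}\label{e.cond}
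\big|X(\omega)-\E[X|\cF(U)](\omega)\big|\le\sup\{|X(\omega)-X(\omega')|:\ \omega'\in\Omega,\ \omega'=\omega\text{ on }U\}.
\end{equation}

\subsection{Conventions}
A constant is \emph{universal} if it depends only on $d$, $r_0$ and the data of Assumption~\ref{as.main}. The letters $C$ and $c$ stand for positive universal constants, unless other dependences are indicated, and may vary between occurrences. Balls are open, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
\[
\cL=\partial_t+V\cdot\nabla-\Delta .
\]
Sub- and supersolutions of the nonlinear equations take values in $[0,1]$ and are classical after the initial time. Discontinuous initial data are understood through Duhamel's formula. We use two standard facts. First, if $0\le u\le1$ and $|\cL u|\le M+1$ for $t>0$, then on $\{t\ge1\}$ the function $u$ is Lipschitz in $x$ and H\"older in $t$ with universal constants. Second, the maximum principle holds in any cylinder $(s,t]\times U$ with $U$ open: if $z$ is continuous on the closure and bounded above, $\cL z\le Mz$ wherever $z>0$, and $z\le0$ on the parabolic boundary, then $z\le0$.

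\subsection{A flux bound and the heat kernel}

\begin{lemma}\label{l.flux}
Almost surely, for all $i$ and all $\varphi\in C_c^\infty(\R\times\R^d)$,
\begin{equation}\label{e.flux}
\Big|\iint V_i\varphi\Big|\le r_0M\iint|\nabla_x\varphi| .
\end{equation}
Whenever this holds, $V_i=\sum_j\partial_{x_j}\Psi_{ij}$ with $\|\Psi_{ij}\|_{L^\infty}\le r_0M$.
\end{lemma}

\begin{proof}
Take $i=1$ and write $x=(s,x')$ and $V=(V_1,V')$. For fixed $t$ and $g\in C_c^1(\R^{d-1})$ let $J(s)=\int V_1(t,s,x')g(x')\,dx'$. Incompressibility gives $J'(s)=\int V'\cdot\nabla g\,dx'$, so
\[
|J(s)-J(s+r_0)|\le r_0M\|\nabla g\|_{L^1}.
\]
The variable $J(s+r_0)$ has mean zero and is independent of $J(s)$. Therefore $J(s)=\E[J(s)-J(s+r_0)\,|\,J(s)]$, and $|J(s)|\le r_0M\|\nabla g\|_{L^1}$ almost surely. By separability and continuity this holds almost surely for all $t,s,g$ at once. Taking $g=\varphi(t,s,\cdot)$ and integrating in $(t,s)$ gives \eqref{e.flux}. The last claim follows by extending the functional $\nabla_x\varphi\mapsto-\iint V_i\varphi$ to $L^1$ with the Hahn--Banach theorem.
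\end{proof}

From now on $\Omega$ denotes the closed, translation invariant set of full measure on which \eqref{e.flux} holds. We use the following theorem of Osada \cite{O}; see also \cite[Section 3]{GMO} and \cite{QX}. The matrix $\Psi$ need not be antisymmetric, and the case of Lipschitz $V$ follows from the smooth case by mollification.

\begin{theorem}[Osada]
Let $V$ be bounded, Lipschitz and divergence free, with $V_i=\sum_j\partial_{x_j}\Psi_{ij}$ and $\Psi\in L^\infty$. The fundamental solution of $\cL$ satisfies, for all $s<t$,
\begin{equation}\label{e.gauss}
\frac{1}{C(t-s)^{d/2}}e^{-\frac{C|x-y|^2}{t-s}}\le\Gamma(t,x;s,y)\le\frac{C}{(t-s)^{d/2}}e^{-\frac{|x-y|^2}{C(t-s)}},
\end{equation}
where $C$ depends only on $d$ and $\|\Psi\|_{L^\infty}$.
\end{theorem}

Write $P_{s,t}g(x)=\int\Gamma(t,x;s,y)g(y)\,dy$, so that $P_{s,t}1=1$. By \eqref{e.gauss} there is a universal $C_0\ge1$ with
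\begin{equation}\label{e.mgf}
\int\Gamma(t,x;s,y)e^{\lambda|x-y|}\,dy\le C_0e^{C_0\lambda^2(t-s)}\quad\text{for all }\lambda\ge0 .
\end{equation}
Duhamel's formula limits the heat that a solution can release. If $0\le u\le1$ and $0\le\cL u\le M+1$ for $t>0$, then
\begin{equation}\label{e.budget}
\int_0^t\!\!\int\Gamma(t,x;s,y)\,\cL u(s,y)\,dy\,ds\le1 .
\end{equation}

\subsection{Two elementary comparisons}

\begin{lemma}\label{l.gronwall}
Let $z\le1$ satisfy $\cL z\le Mz$ wherever $z>0$ in $(s,s+T]\times B_r(x)$, and let $z(s,\cdot)\le0$ in $B_r(x)$. Then $z(s+T,x)\le e^{1+C_1T-r}$, where $C_1=2M+d+1$.
\end{lemma}

\begin{proof}
The function $\phi(t,y)=\exp(C_1(t-s)+\langle y-x\rangle-r)$ satisfies $\cL\phi\ge M\phi$, and $\phi\ge1$ on $\partial B_r(x)$. Apply the maximum principle to $z-\phi$.
\end{proof}

\begin{lemma}\label{l.ode}
Let $g$ be $f_0$ or $f_0+(\beta-\cdot)_+$, and let $a,b\in[0,1)$ with $g>0$ on $[a,1)$. There are $r$ and $T$, depending on $a$ and $b$, with the following property. If $\cL u\ge g(u)$ in $(s,s+T]\times B_r(x)$ and $u(s,\cdot)\ge a$ in $B_r(x)$, then $u(s+T,x)\ge b$.
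\end{lemma}

\begin{proof}
Solve $h'=g(h)$ with $h(0)=a$, and choose $T$ with $h(T)>b$. Apply Lemma~\ref{l.gronwall} to $h(t-s)-u$ with $r$ large.
\end{proof}

\section{Regularity of the Arrival Time}\label{s.arrival}

All estimates in this section and the next hold for every $\omega\in\Omega$.

\subsection{Fronts driven by a heater}
We begin with the fact that a sufficiently large burning region spreads at a linear rate. The proof is in Appendix~\ref{a.spread}.

\begin{lemma}\label{l.spread}
There are universal $R_0,T_0,L\ge1$ with the following property. Call $(t,x)$ \emph{hot} for $u$ if $u(t,\cdot)\ge\beta$ on $B_{R_0}(x)$. If $\cL u\ge f_0(u)$ in $(s,\infty)\times\R^d$ and $(s,x)$ is hot, then $(t,y)$ is hot whenever $t\ge s+T_0+L|x-y|$.
\end{lemma}

We fix once and for all
\begin{equation}\label{e.constants}
\lambda=\frac1{8C_0L},\qquad\mu=\frac\lambda L,\qquad\zeta=\frac\mu8=C_0\lambda^2,\qquad\alpha=\min\{\alpha(\zeta),\theta\}.
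\end{equation}
For a nonempty set $A\subset\R^d$ put $\chi_A=\min\{1,(R_1-\dist(\cdot,A))_+\}$, and let $u^A$ solve
\begin{equation}\label{e.heater}
\cL u^A=f(t,x,u^A)+\chi_A(x)(\beta-u^A)_+,\qquad u^A(0,\cdot)=0 .
\end{equation}
The last term is a heater placed around $A$. Let
\[
m_0(x)=\inf\{t\ge0:(t,x)\text{ is hot for }u^A\}.
\]
By Lemma~\ref{l.ode} with $a=0$ and $b=\beta$, we can fix a universal $R_1$ so that $m_0\le C$ on $A$. Lemma~\ref{l.spread} then gives
\begin{equation}\label{e.m0}
|m_0(x)-m_0(y)|\le T_0+L|x-y|,\qquad m_0(x)\le C+L\dist(x,A).
\end{equation}
Lemma~\ref{l.gronwall}, applied to $u^A$ away from the heater, gives
\begin{equation}\label{e.crude}
u^A(t,x)\le Ce^{C_1t-\dist(x,A)} .
\end{equation}
By comparison $u^A$ is nondecreasing in $A$. Since the coefficients are periodic and $u^A(1,\cdot)\ge0=u^A(0,\cdot)$, we also have
\begin{equation}\label{e.mono}
u^A(t+1,x)\ge u^A(t,x).
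\end{equation}
Finally $u^A$ depends continuously on $\omega$, so $m_0$ is lower semicontinuous in $(x,\omega)$, and in particular measurable.

The goal of the section is to show that, up to a bounded error, $m_0$ is the arrival time of \emph{every} temperature in $(0,1)$. All of these arrival times are then Lipschitz at large scales.

\begin{theorem}\label{t.reg}
There is a universal $\tau$ such that the \emph{arrival time} $m(x)=m(x,A)=(m_0(x)-\tau)_+$ and the sets $A_t=\{m(\cdot,A)\le t\}$ satisfy, for all $s,t\ge0$:
\begin{enumerate}[label=(\roman*)]
\item (Large scale Lipschitz) $m=0$ on $A$, and $|m(x)-m(y)|\le T_0+L|x-y|$.
\item (Behind the front) For each $b<1$ there is $\tau_b \ge 0$, depending only on $b$ and universal constants, such that $u^A(t,x)\ge b$ when $t\ge m(x)+\tau_b$.
\item (Ahead of the front) $u^A(t,x)\le Ce^{-\lambda\dist(x,A_t)}$ and $u^A(t,x)\le Ce^{\mu(t-m(x))}$.
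\item (Bounded speed) $A_s\subset A+B_{C(1+s)}$ and $A_{t+s}\subset A_t+B_{C(1+s)}$.
\end{enumerate}
\end{theorem}

\subsection{The filling time in dimensions two and three}
Write $u=u^A$. Call a point $(t,x)$ with $t\ge0$ \emph{active} if
\[
f(t,x,u(t,x))>\zeta\alpha\quad\text{or}\quad\dist(x,A)\le R_1,
\]
and let $Z_t$ be the set of $x$ for which $(t,x)$ is active. By Assumption~\ref{as.main}(iii), the first alternative forces $u(t,x)>\alpha$, and $\cL u\le\zeta u$ at every point which is not active. Hence
\begin{equation}\label{e.duhamel}
u(t,x)\le(M+1)\int_0^te^{\zeta(t-s)}\int_{Z_s}\Gamma(t,x;s,y)\,dy\,ds .
\end{equation}

\begin{proposition}\label{p.filling}
There is a universal $\tau_0$ such that $m_0(x)\le t+\tau_0$ for every active $(t,x)$.
\end{proposition}

In \cite{CM,F} the filling time comes from a path which joins a given point of the evolving set to the bulk. The next lemma supplies a discrete substitute for that path.

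\begin{lemma}\label{l.parent}
There are universal $h,K>0$ such that, if $u(t,x)\ge\alpha$, then there is an active $(s,y)$ with $s\le t-h$ and $|x-y|\le K+\frac{t-s}{2L}$.
\end{lemma}

\begin{proof}
Suppose there is no such point. Split \eqref{e.duhamel} at $s=t-h$. On the earlier part use \eqref{e.mgf} and Chebyshev's inequality. This gives
\[
u(t,x)\le(M+1)he^{\zeta h}+Ce^{-\lambda K}\int_0^\infty e^{(2\zeta-\mu/2)r}\,dr .
\]
Since $2\zeta=\mu/4$, the right side is less than $\alpha$ for small $h$ and large $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.filling}]
1. Fix $T>0$ and let $D$ be the supremum of $m_0(x)-t$ over active points with $t\le T$. It is finite by \eqref{e.m0} and \eqref{e.crude}. Choose such a point $(t_0,x_0)$ with $m_0(x_0)-t_0\ge D-1$. It suffices to prove $m_0(x_0)\le t_0+C$.

Repeated use of Lemma~\ref{l.parent} gives active points $(t_i,x_i)$ with
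\[
t_{i}\le t_{i-1}-h,\qquad|x_{i}-x_{i-1}|\le K+\frac{t_{i-1}-t_{i}}{2L}.
\]
We stop at the first index $n\ge0$ with $\dist(x_n,A)\le R_1$. There is one because the times are nonnegative. Put $d_i=|x_i-x_0|$. The choice of $(t_0,x_0)$ and \eqref{e.m0} give
\[
t_0+D-1\le m_0(x_0)\le m_0(x_i)+T_0+Ld_i\le t_i+D+T_0+Ld_i ,
\]
and so
\begin{equation}\label{e.fast}
t_0-t_i\le T_0+1+Ld_i .
\end{equation}

2. Next we show that the chain has positive linear density around $x_0$. Call $i\ge1$ a \emph{record} if $\lfloor d_i\rfloor>\lfloor d_l\rfloor$ for all $l<i$. Let $r\in[1,d_n]$ be an integer, let $j$ be the first index with $d_j\ge r$, and let $N$ be the number of records $i\le j$. At a record the running maximum of $\lfloor d_i\rfloor$ increases by at most $|x_i-x_{i-1}|+1$. Using \eqref{e.fast},
\[
d_j-1\le(K+1)N+\frac{t_0-t_j}{2L}\le(K+1)N+\frac{d_j}2+C .
\]
Thus, for integers $r$ with $C\le r\le d_n$, there are at least $cr$ records $i<n$ with $x_i\in B_r(x_0)$. Distinct records lie in distinct unit shells around $x_0$, so the corresponding balls $B_{R_0+1}(x_i)$ have bounded overlap.

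3. Let $\rho=2^{k_1}$, with a universal integer $k_1$ to be chosen, and let $t_*=t_0+1+\rho^2$. If $d_n<\rho$, then $m_0(x_0)\le C+L(\rho+R_1)$ by \eqref{e.m0}. If some $(t,y)$ with $t\le t_*$ and $y\in B_\rho(x_0)$ is hot, then $m_0(x_0)\le t_*+T_0+L\rho$. In both cases we are done. We assume that neither occurs and derive a contradiction.

Let $i<n$ be a record with $d_i<\rho$, and let $t\in[t_0+1,t_*]$ with $t-t_i\in\Z$. We have $f(t_i,x_i,u(t_i,x_i))>\zeta\alpha$, and $u(t,x_i)\ge u(t_i,x_i)$ by \eqref{e.mono}. If $u(t,x_i)\le\beta$, then periodicity and Assumption~\ref{as.main}(iv) give $f(t,x_i,u(t,x_i))\ge\kappa(\zeta\alpha)$. If $u(t,x_i)>\beta$, then, since $(t,x_i)$ is not hot, $u(t,\cdot)=\beta$ at some point of $B_{R_0}(x_i)$. There the reaction is at least $f_0(\beta)$. In either case the uniform continuity of $u$ and $f$ yields
\[
\int_t^{t+1}\!\!\int_{B_{R_0+1}(x_i)}\cL u\ge c .
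\]
Now take $r=2^k$ with $k_0\le k\le k_1$, where $k_0$ is a large universal integer independent of $k_1$. Set
\[
Q_r=(t_*-r^2,\,t_*-r^2/4)\times B_{2r}(x_0).
\]
Summing over $t$ and over the records from Step 2 gives $\iint_{Q_r}\cL u\ge cr^3$. The sets $Q_r$ are disjoint, and $\Gamma(t_*,x_0;\cdot)\ge cr^{-d}$ on $Q_r$ by \eqref{e.gauss}. Since $d\le3$, \eqref{e.budget} implies
\[
1\ge c\sum_{k=k_0}^{k_1}2^{(3-d)k}\ge c(k_1-k_0).
\]
This is false when $k_1$ is a large enough universal integer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.reg}]
Take $\tau=\tau_0+T_0$. Points of $\{0\}\times A$ are active, so (i) follows from Proposition~\ref{p.filling} and \eqref{e.m0}. Part (ii) follows from Lemma~\ref{l.spread} and Lemma~\ref{l.ode} with $a=\beta$.

For (iii) we may assume $x\notin A_t$. If $y\in Z_s$ with $s\le t$, then $m_0(y)\le s+\tau_0$. Hence the closed ball of radius $(t-s)/L$ around $y$ lies in $A_t$, and
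\[
|x-y|\ge\dist(x,A_t)+(t-s)/L .
\]
By \eqref{e.duhamel} and \eqref{e.mgf},
\[
u(t,x)\le Ce^{-\lambda\dist(x,A_t)}\int_0^\infty e^{(2\zeta-\mu)r}\,dr ,
\]
which is the first bound. The second follows because $m(x)\le t+T_0+L\dist(x,A_t)$.

For (iv), let $x\in A_{t+s}$ and $s'=s+\tau_\beta$. Outside the heater $\cL u\le Mu$, and the heater lies within distance $R_1$ of $A_t$. So (ii), (iii), Duhamel's formula and \eqref{e.mgf} give
\[
\beta\le u(t+s',x)\le Ce^{Cs'-\lambda\dist(x,A_t)} .
\]
Thus $\dist(x,A_t)\le C(1+s)$. The first inclusion follows in the same way from \eqref{e.crude}.
\end{proof}

By (ii) and (iii) there is a universal integer $\sigma\ge1$ such that every $u=u^A$ satisfies
\begin{equation}\label{e.wait}
u(t,x)\ge\alpha/2\quad\Longrightarrow\quad u(t+\sigma,x)\ge\beta .
\end{equation}

\section{Stability and Localization}

\subsection{Stability up to a logarithmic delay}
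Gronwall's inequality lets an error grow like $e^{Mt}$. This growth can only happen in the reaction zone, and \eqref{e.wait} allows us to discard it at the price of a delay $\sigma$. As in \cite[Section 5.1]{F}, we repeat this step many times.

\begin{proposition}\label{p.stability}
Let $U\subset\R^d$ be open, $T\ge2$, and $F=f+\chi(x)(\beta-\cdot)_+$ with $0\le\chi\le1$. Let $u,v,w$ be continuous on $[0,\infty)\times\overline U$, with $w\ge0$ and
\[
\cL u\ge F(t,x,u),\qquad\cL v\le F(t,x,v),\qquad\cL w\ge\zeta w\quad\text{in }(0,\infty)\times U .
\]
Assume that $u$ satisfies \eqref{e.mono} and \eqref{e.wait}, that $v\le u+w$ on the parabolic boundary of $(0,T]\times U$, and that in $[0,T]\times U$
\begin{equation}\label{e.wsmall}
w\le\tfrac\alpha4e^{-\frac\mu2\min\{t,T-t\}}\quad\text{wherever }u<\beta\text{ and }v>\alpha .
\end{equation}
Then there is an integer $0\le n\le C\log T$ such that
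\[
v(t,x)\le u(t+n,x)+w(t,x)\quad\text{in }[0,T]\times U .
\]
\end{proposition}

\begin{proof}
Let $u_k=u(\cdot+k\sigma,\cdot)$, $z_k=v-u_k$ and $E_k=\{u_k<\beta,\ v>\alpha\}$. The $u_k$ are supersolutions and increase with $k$, so $z_k$ and $E_k$ decrease. At points where $z_k>0$, Assumption~\ref{as.main}(i)--(iii) gives
\begin{equation}\label{e.zk}
\cL z_k\le Mz_k\ \text{ on }E_k,\qquad\cL z_k\le\zeta z_k\ \text{ off }E_k .
\end{equation}
The term containing $\chi$ is nonincreasing in the temperature, so it does not affect these inequalities.

Divide $[0,T]$ into consecutive intervals $I_k=[t_k,t_{k+1}]$, $0\le k<N$, such that
\[
M|I_k|\le\log2+\tfrac\mu2\dist(I_k,\{0,T\}).
\]
The lengths may grow geometrically away from both endpoints, so we can take $N\le C\log T$. Let $\ep_k=\frac\alpha4\exp(-\frac\mu2\dist(I_k,\{0,T\}))$. Then $\ep_ke^{M|I_k|}\le\alpha/2$, and $w\le\ep_k$ on $E_0\cap(I_k\times U)$.

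We claim that $z_k\le w$ on $[0,t_k]\times U$. This holds for $k=0$. Assume it for some $k<N$, and on $I_k\times U$ set
\[
\phi=w+\ep_k\big(e^{M(t-t_k)}-1\big),\quad\text{so that}\quad\cL\phi\ge\zeta w+M(\phi-w)+M\ep_k .
\]
As $\zeta\le M$, we have $\cL\phi\ge\zeta\phi$ everywhere and $\cL\phi\ge M\phi$ on $E_k$. By \eqref{e.zk} and the maximum principle, $z_k\le\phi$ on $I_k\times U$. At points of $E_k\cap(I_k\times U)$ it follows that $z_k\le\ep_ke^{M|I_k|}\le\alpha/2$. There $u_k>\alpha/2$, and so $u_{k+1}\ge\beta$ by \eqref{e.wait}.

Since $E_{k+1}\subset E_k$, this shows that $E_{k+1}$ does not meet $I_k\times U$. In that cylinder $\cL z_{k+1}\le\zeta z_{k+1}$ wherever $z_{k+1}>0$, and $z_{k+1}\le z_k\le w$ on its parabolic boundary. Hence $z_{k+1}\le w$ on $I_k\times U$. At earlier times $z_{k+1}\le z_k\le w$. This proves the claim, and the proposition follows with $n=N\sigma$.
\end{proof}

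A first consequence is that exponential tails in the initial data have little effect.

\begin{lemma}\label{l.exterior}
Let $U=\{\dist(\cdot,A)>R_1\}$. Let $v:[0,\infty)\times\R^d\to[0,1]$ be continuous, with $\cL v\le f(t,x,v)$ in $(0,\infty)\times U$ and $v(0,\cdot)\le Ke^{-\lambda\dist(\cdot,A)}$. Then, with $C$ depending also on $K$,
\[
v(t,x)\le C(2+t)^Ce^{\mu(t-m(x,A))}.
\]
\end{lemma}

\begin{proof}
For $x\notin U$ we have $m(x,A)\le C$ and there is nothing to prove. Let
\[
w(t,\cdot)=K'e^{\zeta t}P_{0,t}\,e^{-\lambda\dist(\cdot,A)} .
\]
On $\partial U$ the lower bound in \eqref{e.gauss} gives $w\ge cK'e^{\zeta t}(1+t)^{-d/2}$. So for large $K'\ge K$ we have $v\le w$ on the parabolic boundary. By \eqref{e.mgf} and Theorem~\ref{t.reg}(i),
\[
w(t,x)\le Ce^{\mu t/4-\lambda\dist(x,A)}\le Ce^{\mu t/4-\mu m(x,A)} .
\]
Take $u=u^A(\cdot+n_0,\cdot)$ with $n_0$ a positive integer. Where $u(t,x)<\beta$ we have $m(x,A)>t+n_0-\tau_\beta$. Thus \eqref{e.wsmall} holds for every $T$ once $n_0$ is large. Apply Proposition~\ref{p.stability} with $\chi=0$ and $T=2+t$, and bound $u^A(t+n_0+n,x)$ by Theorem~\ref{t.reg}(iii).
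\end{proof}

\subsection{Dependence on the initial set}

\begin{lemma}\label{l.sets}
Let $A,A'$ be nonempty, $x\in\R^d$ and $t\ge0$.
\begin{enumerate}[label=(\roman*)]
\item $m(x,A)\le t+m(x,A_t)+C$. If $m(x,A)\ge t$, then also
\[
m(x,A)\ge t+m(x,A_t)-C\log(2+m(x,A)-t).
\]
\item If $A'\subset A+B_r$, then $m(x,A)\le m(x,A')+C+Lr$.
\item There is a universal $C_2$ such that, if $A\cap B_r(x)\subset A'$ for some $r\ge C_2(1+\dist(x,A))$, then $m(x,A')\le m(x,A)+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Theorem~\ref{t.reg}(i),(ii) there is an integer $0\le n\le t+C$ such that $u^A\ge\beta$ on the support of $\chi_{A_t}$ at all times after $n$. Then $u^A(n+\cdot,\cdot)$ is a supersolution of the problem defining $u^{A_t}$, which gives the upper bound. For the lower bound, Theorem~\ref{t.reg}(iii) and $A\subset A_t$ show that $v=u^A(\lfloor t\rfloor+\cdot,\cdot)$ satisfies the hypotheses of Lemma~\ref{l.exterior} for the set $A_t$. Evaluate the conclusion at $x$ and at the time $m(x,A)-\lfloor t\rfloor+\tau_\beta$, when $v\ge\beta$.

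(ii) We have $A'\subset A_t$ for $t=T_0+Lr$. Use (i) and monotonicity in the set.

(iii) In $B_{r-R_1}(x)$ we have $\chi_A\le\chi_{A'}$, so Lemma~\ref{l.gronwall} applies to $u^A-u^{A'}$. Let $s=m(x,A)+\tau_\beta\le C+L\dist(x,A)$. If $C_2$ is large we get $u^{A'}(s,x)\ge\beta/2$. Then $m(x,A')\le s+C$ by Theorem~\ref{t.reg}(iii).
\end{proof}

\subsection{Dependence on the medium}
Diffusion has infinite speed, so the arrival time depends on the coefficients everywhere. Up to a logarithmic error, however, it is determined by the region which the front has crossed.

\begin{lemma}\label{l.medium}
Let $m,m'$ be the arrival times from $A$ in two media $\omega,\omega'\in\Omega$.
\begin{enumerate}[label=(\roman*)]
\item If $\omega=\omega'$ on $\R^d\setminus A$, then $|m(x)-m'(x)|\le C\log(2+\dist(x,A))$.
\item If $t\ge2$ and $\omega=\omega'$ on an open set $U\supset\{m\le t\}$, then $|m\wedge t-m'\wedge t|\le C\log t$ on $\R^d$.
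\end{enumerate}
\end{lemma}

\begin{proof}
Let $u,u'$ be the two solutions of \eqref{e.heater}. For (i), apply Lemma~\ref{l.exterior} in the medium $\omega$ to $v=u'$, at time $m'(x)+\tau_\beta$. Then exchange the media.

For (ii), let $s=\min\{t,\inf_{\R^d\setminus U}m'\}$, so that both $m$ and $m'$ are at least $s$ outside $U$. We claim that
\begin{equation}\label{e.claim}
m'(x)\le s+1\quad\Longrightarrow\quad m(x)\le m'(x)+C\log t,
\end{equation}
and that the same holds with $m$ and $m'$ exchanged.

If $s\le C$ this follows from Theorem~\ref{t.reg}(i),(iv). Otherwise, by Theorem~\ref{t.reg}(iii), we can take $T=s-C\ge2+\tau_\beta$ so that
\[
u'(r,\cdot)\le w(r):=\tfrac\alpha4e^{-\mu(T-r)}\quad\text{on }\partial U .
\]
Proposition~\ref{p.stability} with $v=u'$ and $\chi=\chi_A$ gives $u'(r,\cdot)\le u(r+n,\cdot)+\alpha/4$ in $U$ for $r\le T$, where $n\le C\log t$. Suppose that $m'(x)\le T-\tau_\beta$. Then $x\in U$, and taking $r=m'(x)+\tau_\beta$ gives $u(r+n,x)\ge\beta/2$. So $m(x)\le m'(x)+C\log t$. Every other $x$ with $m'(x)\le s+1$ is within distance $C$ of such a point by Theorem~\ref{t.reg}(iv), and the large scale Lipschitz bound completes the proof of \eqref{e.claim}. This argument is symmetric in the two media.

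It follows that $|m\wedge s-m'\wedge s|\le C\log t$. If $s<t$, choose $x\notin U$ with $m'(x)\le s+1$. Then \eqref{e.claim} gives $t\le m(x)\le s+C\log t$. So in all cases $t-s\le C\log t$, and (ii) follows.
\end{proof}

\section{Bound on the Random Fluctuations}

The arrival time from any deterministic set is concentrated around its mean.

\begin{proposition}\label{p.fluct}
Let $A$ be nonempty, $t\ge2$ and $\dist(x,A)\le t$. For all $\xi>0$,
\[
\P\Big(|m(x,A)-\E m(x,A)|>\xi\sqrt{t\log t}\Big)\le Ce^{-\xi^2/C}.
\]
\end{proposition}

As in \cite{ACS,AC,F,ZZ1}, we reveal the medium in the order in which the front meets it and apply Azuma's inequality. By Lemma~\ref{l.medium}, the revealed coefficients locate the front only up to a logarithmic error, so the exploration moves in steps of length comparable to $\log t$. The proof is given in Appendix~\ref{a.mart}.

\section{The Deterministic Part of the Error}

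\subsection{Approximate additivity and the flame speed}
Fix $e\in S^{d-1}$, let $H(e)=\{x\cdot e\le0\}$, and put $\psi(r)=\E m(re,H(e))$. By stationarity $\E m(x,H(e)+se)=\psi(x\cdot e-s)$. Since $m$ is nonincreasing in the set, $\psi$ is nondecreasing.

\begin{lemma}\label{l.additive}
For $r\ge2$ and $0\le s\le r$, we have $|\psi(r+s)-\psi(r)-\psi(s)|\le C\sqrt r\log r$.
\end{lemma}

\begin{lemma}\label{l.speed}
There is $\bar c(e)\in[1/L,C]$ such that $|\psi(r)-r/\bar c(e)|\le C\sqrt r\log r$ for $r\ge2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l.additive}]
Write $A=H(e)$, $A'=A+re$ and $x=(r+s)e$. Let $B$ be the ball of radius $3C_2r$ around $x$. Apply Proposition~\ref{p.fluct} and a union bound to the lattice points within distance $\sqrt d$ of $B$, and then use Theorem~\ref{t.reg}(i). This gives a random variable $W$ with
\[
|m(y,A)-\psi(y\cdot e)|\le W\ \text{ for all }y\in B,\qquad\E W\le C\sqrt r\log r .
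\]
For $t_+=\psi(r)+W$ we have $A'\cap B\subset A_{t_+}$. By Lemma~\ref{l.sets}(i),(iii),
\[
m(x,A)\le t_++m(x,A_{t_+})+C\le t_++m(x,A')+C .
\]
Next let $t_-=\psi(r)-W-1$. If $t_-\ge0$, then $A_{t_-}\cap B\subset A'$, $\dist(x,A_{t_-})\le2r$, and $m(x,A)\ge t_-$. The same lemma gives
\[
m(x,A)\ge t_-+m(x,A')-C\log r .
\]
If $t_-<0$ this inequality holds simply because $A\subset A'$. Take expectations in both bounds and use $\E m(x,A')=\psi(s)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.speed}]
Sum Lemma~\ref{l.additive} with $s=r$ over dyadic scales. The limit $\bar\psi(r)=\lim_k2^{-k}\psi(2^kr)$ exists for $r>0$, and $|\bar\psi(r)-\psi(r)|\le C\sqrt r\log r$ for $r\ge2$. By Lemma~\ref{l.additive} again, $\bar\psi$ is additive. It is also monotone, hence linear. Its slope lies in $[1/C,L]$ by Theorem~\ref{t.reg}(i),(iv).
\end{proof}

\subsection{Dependence of the speed on the direction}

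\begin{lemma}\label{l.lip}
For $e,e'\in S^{d-1}$, we have $|\bar c(e)-\bar c(e')|\le C|e-e'|$.
\end{lemma}

\begin{proof}
We may assume $e\ne e'$ and $e\cdot e'>0$. For $r\ge1$, the set $H(e)\cap B_{2C_2r}(re)$ lies in $H(e')+B_{Cr|e-e'|}$. By Lemma~\ref{l.sets}(ii),(iii),
\[
m(re,H(e'))\le m(re,H(e))+C+Cr|e-e'| .
\]
Take expectations, divide by $r$ and let $r\to\infty$. This gives $e\cdot e'/\bar c(e')\le1/\bar c(e)+C|e-e'|$. The claim follows by symmetry and the bounds on $\bar c$.
\end{proof}

\subsection{General initial sets}
The function $\bar H(p)=\bar c(p/|p|)|p|$, with $\bar H(0)=0$, is Lipschitz and $1$-homogeneous, and $|p|/L\le\bar H(p)\le C|p|$. By the standard theory of viscosity solutions, \eqref{e.eikonal} has a unique nonnegative Lipschitz solution $\bar m$, and its Lipschitz constant is at most $L$. For any $T$ the truncation $\bar m\wedge T$ is a subsolution outside $A$. Indeed, it is a locally uniform limit of functions $g(\bar m)$ with $g$ smooth and $0<g'\le1$, and these are subsolutions by homogeneity.

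\begin{proposition}\label{p.general}
Let $q\ge1$ and $t\ge2$. With $C$ depending also on $q$, the following holds with probability at least $1-Ct^{-q}$. For all nonempty closed $A$ and all $x_0$ with $|x_0|\le t$ and $\dist(x_0,A)\le t$,
\[
|m(x_0,A)-\bar m(x_0,A)|\le Ct^{3/4}\log^{1/2}t .
\]
\end{proposition}

\begin{proof}
1. We may assume that $t$ is large. Set
\[
\delta=t^{-1/4}\log^{1/2}t,\qquad r=t^{1/2}\log t,\qquad\rho=\delta t,
\]
so that $r^{1/2}\log t=r^2/\rho=\delta r$. Let $\Pi(x,e)=\{y:(x-y)\cdot e\ge r\}$. With probability at least $1-Ct^{-q}$,
\begin{equation}\label{e.good}
|m(x,\Pi(x,e))-r/\bar c(e)|\le C\delta r\quad\text{for all }x\in B_{t^2},\ e\in S^{d-1}.
\end{equation}
For lattice points $x$ and directions in a $t^{-1}$-net, this follows from Proposition~\ref{p.fluct} with $\xi=C\sqrt{\log t}$, Lemma~\ref{l.speed} and a union bound. Moving $(x,e)$ to the nearest such pair changes both terms by at most $C$, by Theorem~\ref{t.reg}(i), Lemma~\ref{l.sets}(ii),(iii) and Lemma~\ref{l.lip}. The rest of the proof is deterministic, given \eqref{e.good}.

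Fix $A$ and $x_0$, write $m=m(\cdot,A)$, and let $T=Lt$. The function
\[
\hat m(x)=\inf_y\,\big(m(y)+L|x-y|\big)
\]
is nonnegative and $L$-Lipschitz, vanishes on $A$, and satisfies $m-T_0\le\hat m\le m$. Both $\hat m(x_0)$ and $\bar m(x_0)$ are at most $T$.

2. We show that $\hat m$ is an approximate solution. Let $x_1\in B_{t^2}$ and $p\in\R^d$. Write $p=|p|e$ with $e\in S^{d-1}$, and let $\Pi=\Pi(x_1,e)$ and $B=B_{\Lambda r}(x_1)$, where $\Lambda$ is a large universal constant.

\smallskip
\emph{(a) If $\hat m(x)\wedge T\le\hat m(x_1)\wedge T+p\cdot(x-x_1)+\frac{|x-x_1|^2}{2\rho}$ for all $x$, then $\bar H(p)\le1+C\delta$.}
\smallskip

We may assume $\bar H(p)\ge1$, so $|p|\ge c$. Let $s=\hat m(x_1)\wedge T-r|p|+\Lambda^2\delta r$, which is less than $T$. On $\Pi\cap B$ we have $\hat m\le s$. Hence $s\ge0$ and $\Pi\cap B\subset A_{s+T_0}$. By Lemma~\ref{l.sets}(i),(iii) and \eqref{e.good},
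\[
\hat m(x_1)\wedge T\le m(x_1)\le s+m(x_1,\Pi)+C\le s+r/\bar c(e)+C\delta r .
\]
Thus $|p|\le1/\bar c(e)+C\delta$, which proves (a).

\smallskip
\emph{(b) If $\hat m(x_1)\ge\rho$ and $\hat m(x)\ge\hat m(x_1)+p\cdot(x-x_1)-\frac{|x-x_1|^2}{2\rho}$ for all $x$, then $\bar H(p)\ge1-C\delta$.}
\smallskip

Here $|p|\le L$. Let $s=\hat m(x_1)-r|p|-\Lambda^2\delta r$. For large $t$ we have $s\ge0$ and $0\le m(x_1)-s\le(L+1)r$. By Theorem~\ref{t.reg}(iv), $\dist(x_1,A_s)\le Cr$ with $C$ independent of $\Lambda$. On $B\setminus\Pi$ we have $m>s$, so $A_s\cap B\subset\Pi$. If $\Lambda$ is large enough, Lemma~\ref{l.sets}(iii),(i) and \eqref{e.good} give
\[
r/\bar c(e)-C\delta r\le m(x_1,\Pi)\le m(x_1,A_s)+C\le m(x_1)-s+C\log t\le r|p|+C\delta r .
\]
This proves (b).

3. For a large constant $K$, let $(x_1,y_1)$ maximize
\[
\Phi(x,y)=\hat m(x)\wedge T-(1+K\delta)\bar m(y)-\frac{|x-y|^2}{2\rho}-\delta\langle y-x_0\rangle .
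\]
Comparing with $(x_0,x_0)$ and with $(y_1,y_1)$ gives $|y_1-x_0|\le Ct/\delta$ and $|x_1-y_1|\le2L\rho$. So $x_1\in B_{t^2}$, and (a) applies with $p=(x_1-y_1)/\rho$. If $y_1\notin A$, the supersolution property of $\bar m$ gives $\bar H(p')\ge1+K\delta$ for some $p'$ with $|p'-p|\le\delta$. This contradicts (a) when $K$ is large. Therefore $y_1\in A$, and $\Phi(x_0,x_0)\le\hat m(x_1)\le2L^2\rho$. We conclude that $m(x_0)\le\bar m(x_0)+C\rho$.

For the opposite bound, let $(x_1,y_1)$ maximize
\[
\Phi(x,y)=(1-K\delta)(\bar m(y)\wedge T)-\hat m(x)-\frac{|x-y|^2}{2\rho}-\delta\langle y-x_0\rangle .
\]
The same bounds on $x_1$ and $y_1$ hold. Let $p=(y_1-x_1)/\rho$. If $y_1\notin A$, the subsolution property of $\bar m\wedge T$ gives $\bar H(p')\le1-K\delta$ for some $p'$ with $|p'-p|\le\delta$. For large $K$, (b) then forces $\hat m(x_1)<\rho$. Using Theorem~\ref{t.reg}(iv), we see that in every case $\dist(y_1,A)\le C\rho$. Hence $\Phi(x_0,x_0)\le\bar m(y_1)\le C\rho$, and $\bar m(x_0)\le m(x_0)+C\rho$.
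\end{proof}

\subsection{Return to the initial value problem}

\begin{proof}[Proof of Theorems~\ref{t.main} and \ref{t.hom}]
Let $u$ solve \eqref{e.rda} with data satisfying \eqref{e.data}. We claim that for each $b<1$, with constants depending also on $a$, $b$ and $R$,
\begin{equation}\label{e.cauchy}
u(s,x)\ge b\ \text{ for }s\ge m(x,A)+C,\qquad u(s,x)\le C(2+s)^Ce^{\mu(s-m(x,A))} .
\end{equation}
The upper bound is Lemma~\ref{l.exterior}, applied to the larger solution with initial data $\min\{1,e^{\lambda(2R-\dist(\cdot,A))}\}$. For the lower bound we may pass to smaller continuous data which equal $a$ on $A+B_{R-1}$. If $R$ is large, Lemma~\ref{l.ode} shows that every point of $A$ is hot at some bounded time. By Lemma~\ref{l.spread} there is a bounded integer $n$ such that $u\ge\beta$ on the support of $\chi_A$ after time $n$. So $u(n+\cdot,\cdot)$ is a supersolution of \eqref{e.heater} and lies above $u^A$. Theorem~\ref{t.reg}(ii) now gives the lower bound.

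For Theorem~\ref{t.main}, fix $a=\beta$ and take $A=H(e)-Re$. By \eqref{e.cauchy} and Lemma~\ref{l.sets}(ii), $|\mathcal T(te)-m(te,H(e))|\le C\log t$. The theorem follows from Proposition~\ref{p.fluct} and Lemmas~\ref{l.speed} and \ref{l.lip}.

The quantitative part of Theorem~\ref{t.hom} follows from \eqref{e.cauchy} and Proposition~\ref{p.general}. By the Borel--Cantelli lemma, almost surely the conclusion of that proposition with $q=2$ holds for all large integers $t$. Let $O$ be open and nonempty, and put $O^h=\{\dist(\cdot,\R^d\setminus O)\ge h\}$ for small $h>0$. When $\ep R\le h$, the unscaled solution lies between those with initial data $a\one_{\ep^{-1}O^h+B_R}$ and $\one_{\ep^{-1}\overline O+B_R}$. Also $\bar m(x/\ep,A/\ep)=\bar m(x,A)/\ep$. It follows that, locally uniformly, $u^\ep\to0$ in $\{t<\bar m(x,\overline O)\}$ and $u^\ep\to1$ in $\{t>\bar m(x,O^h)\}$. Finally $\bar m(\cdot,O^h)\to\bar m(\cdot,\overline O)$ locally uniformly as $h\to0$, by stability and uniqueness for \eqref{e.eikonal}.
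\end{proof}

\appendix

\section{The martingale argument}\label{a.mart}

We prove Proposition~\ref{p.fluct}. By Lemma~\ref{l.sets}(iii) we may assume that $A$ is bounded. Write $m=m(\cdot,A)$ and $T=T_0+Lt$, so that $m(x)\le T$. The claim is trivial for bounded $t$, so assume that $t$ is large. Let $\ell=C_*\log t\le T$. Here the universal constant $C_*$ is chosen so that $\ell/4$ exceeds $T_0+L\sqrt d$ and also exceeds the error in Lemma~\ref{l.medium}(ii) for times up to $2T$. Put $n=\lceil T/\ell\rceil$.

By Lemma~\ref{l.medium}(ii) and \eqref{e.cond}, for each open set $D$, each $y\in\R^d$ and $1\le k\le n$,
\begin{equation}\label{e.known}
\big|m(y)\wedge k\ell-\E[m(y)\wedge k\ell\,|\,\cF(D)]\big|\le\ell/4\quad\text{a.s. on }\{A_{k\ell}\subset D\}.
\end{equation}

\subsection{The exploration}
Let $K$ be a large universal constant. We define increasing random bounded open sets $D_1,\dots,D_n$, each taking finitely many values. Set $D_1=A+B_{K\ell}$. On the event $\{D_k=D\}$ set
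\[
Y_k=\big\{y\in\Z^d\cap D:\ \E[m(y)\wedge k\ell\,|\,\cF(D)]\le(k-\tfrac12)\ell\big\},\qquad D_{k+1}=D\cup(Y_k+B_{K\ell}).
\]
Then $D_k\subset D_{k+1}\subset D_k+B_{K\ell}$. We claim that almost surely
\begin{equation}\label{e.track}
A_{k\ell}\subset D_k\subset A_{k\ell}+B_{K\ell}.
\end{equation}
For $k=1$ this is Theorem~\ref{t.reg}(iv). If it holds for $k$, then \eqref{e.known} gives
\[
\Z^d\cap A_{(k-3/4)\ell}\subset Y_k\subset A_{k\ell}.
\]
The second inclusion gives the upper bound in \eqref{e.track} for $k+1$. By the first inclusion and Theorem~\ref{t.reg}(i), every point of $A_{(k-1)\ell}$ is within distance $\sqrt d$ of $Y_k$. Since $A_{(k+1)\ell}\subset A_{(k-1)\ell}+B_{C\ell}$, the lower bound follows when $K$ is large.

The step from $D_k=D$ to $D_{k+1}\supset D$ uses only $\cF(D)$. By induction, therefore, $\{D_k=D\}\in\cF(D)$ for every $D$. For the same reason the $\sigma$-algebras
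\[
\cG_k=\big\{G:\ G\cap\{D_k=D\}\in\cF(D)\text{ for every value }D\text{ of }D_k\big\}
\]
increase with $k$. On $\{D_k=D\}$, conditioning on $\cG_k$ is the same as conditioning on $\cF(D)$.

\subsection{Bounded increments}
Let $X_k=\E[m(x)|\cG_k]$, and for a deterministic set $D$ let $\nu(D)=\E m(x,D)$. Below, $O(\ell)$ denotes a quantity almost surely bounded by $C\ell$ in absolute value. First,
\begin{equation}\label{e.split}
m(x)=m(x)\wedge k\ell+m(x,D_k)+O(\ell).
\end{equation}
If $m(x)\ge k\ell$ this follows from \eqref{e.track} and Lemma~\ref{l.sets}(i),(ii). Otherwise $x\in D_k$ and $m(x,D_k)=0$.

Let $D$ be a value of $D_k$ and let $D^+=D+B_{r_0}$. By Lemma~\ref{l.sets}(ii), Lemma~\ref{l.medium}(i) and \eqref{e.cond},
\[
m(x,D)=\E[m(x,D^+)\,|\,\cF(\R^d\setminus D^+)]+O(\ell).
\]
The conditional expectation on the right is independent of $\cF(D)$. Hence $\E[m(x,D)|\cF(D)]=\nu(D)+O(\ell)$. Conditioning \eqref{e.split} on $\cG_k$ and using \eqref{e.known}, we obtain
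\[
X_k=m(x)\wedge k\ell+\nu(D_k)+O(\ell).
\]
Lemma~\ref{l.sets}(ii) gives $|\nu(D_{k+1})-\nu(D_k)|\le C\ell$, and so $|X_{k+1}-X_k|\le C\ell$.

Since $D_1$ is deterministic, $X_1$ is within $C\ell$ of a constant, and thus $X_1=\E m(x)+O(\ell)$. Since $m(x)\le n\ell$, we have $x\in D_n$ and $X_n=m(x)+O(\ell)$. Azuma's inequality now gives, for $s>0$,
\[
\P\big(|m(x)-\E m(x)|>s+C\ell\big)\le2\exp\Big(-\frac{s^2}{Cn\ell^2}\Big).
\]
As $n\ell^2\le Ct\log t$, Proposition~\ref{p.fluct} follows. \qed

\section{Spreading from a hot ball}\label{a.spread}

We prove Lemma~\ref{l.spread}. The idea is that the boundary of a hot region of size $R$ would release heat at a rate of order $R^{d-1}$, while \eqref{e.budget} allows only $R^{d-2}$ on the diffusive time scale.

\begin{proof}[Proof of Lemma~\ref{l.spread}]
1. Let $R$ be large, and let $u$ solve $\cL u=f_0(u)$ with $u(0,\cdot)=\beta\one_{B_R}$. Put $\eta=(\beta-\theta)/4$ and $T=\delta R^2$. By \eqref{e.gauss} we can fix a universal $\delta\in(0,1)$ such that
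\begin{equation}\label{e.tail}
\int_{|y-x|\ge R/2}\Gamma(t,x;s,y)\,dy\le\eta/2\quad\text{for }0<t-s\le6T .
\end{equation}
Since $\cL u\ge0$, it follows that $u\ge\beta-\eta$ on $[0,T]\times B_{R/2}$.

On $[0,T]\times B_{4R}$ we have $\Gamma(2R^2,0;\cdot)\ge cR^{-d}$. So by \eqref{e.budget} there is $t_1\in[T/2,T]$ with
\[
\int_{B_{4R}}f_0(u(t_1,y))\,dy\le CR^{d-2}.
\]
For large $R$ we have $t_1\ge1$, so $|\nabla u(t_1,\cdot)|\le C$. The function
\[
g=\min\{\eta,(\beta-\eta-u(t_1,\cdot))_+\}
\]
vanishes on $B_{R/2}$. It satisfies $|\nabla g|\le Cf_0(u(t_1,\cdot))$ almost everywhere, because $f_0\ge c$ on $[\beta-2\eta,\beta-\eta]$. The Poincar\'e inequality in $L^1$ gives $\int_{B_{4R}}g\le CR^{d-1}$. Therefore
\[
\big|B_{4R}\cap\{u(t_1,\cdot)<\beta-2\eta\}\big|\le CR^{d-1}.
\]

2. Let $t\in[2T,6T]$ and $x\in B_{3R}$. Then $\Gamma(t,x;t_1,\cdot)\le CR^{-d}$. Together with \eqref{e.tail} this gives, for large $R$,
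\[
u(t,x)\ge P_{t_1,t}u(t_1,\cdot)(x)\ge(\beta-2\eta)\big(1-\tfrac\eta2-\tfrac CR\big)\ge\beta-3\eta>\theta .
\]
Apply Lemma~\ref{l.ode} with $a=\beta-3\eta$ and $b=\beta$. Its radius and time do not depend on $R$, so for large $R$ we get $u\ge\beta$ on $[3T,6T]\times B_{2R}$. Fix such a universal $R=R_0$, and set $T_0=3T$ and $L=\max\{1,T_0/R_0\}$.

3. These estimates are uniform under translations in space and time. By comparison, for any supersolution, if $(s,x)$ is hot then so is $(t,y)$ whenever $t-s\in[T_0,2T_0]$ and $|y-x|\le R_0$. By iteration the same is true whenever $t-s\in[kT_0,2kT_0]$ and $|y-x|\le kR_0$ for some integer $k\ge1$. If $t-s\ge T_0+L|x-y|$, both conditions hold with $k=\lfloor(t-s)/T_0\rfloor$.
\end{proof}

\end{document}
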